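# Quantum Walk on Long Range Percolation Clusters: Scaling Limits and Extended States

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Schrödinger evolution generated by the adjacency operator of long range percolation on $\mathbb Z^d$, $d\ge1$, where the probability of an edge $\{x,y\}$ decays like $|x-y|^{-s}$. For $s\in(d,d+1)$ and $\alpha=s-d$, we prove that the position at time $T$, divided by $T^{1/\alpha}$, has a quenched limit law. The absolutely continuous part of the wave converges to an explicit mixture of $\alpha$-stable laws, and the singular part does not move on this scale. The disorder is static and stays fixed as $T\to\infty$. We also prove, for every $s\in(d,2d)$, that spread-out models of large mean degree have absolutely continuous spectrum carrying almost all of the mass. The proofs combine a formula for the current through a long edge, an ergodic theorem for extended states, and an induction on scales in which long edges act as absorbers.

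## 1. Introduction

How a particle spreads through a disordered medium is a basic question of probability and mathematical physics. For a classical particle on a percolation cluster much is known. In the nearest neighbor model, simple random walk scales to Brownian motion [BB]. In long range percolation (LRP), each pair $x,y\in\mathbb Z^d$ is joined independently with probability $p(x-y)$. We assume
$$p(x)=p(-x)<1,\qquad p(x)\sim\beta|x|^{-s}\quad\text{as }|x|\to\infty,\tag{1.1}$$
with $\beta>0$. Crawford and Sly [CS] proved that for $s\in(d,d+1)$ the walk on the infinite cluster scales to a stable process of index $\alpha=s-d$. Berger and Tokushige [BT] extended this to $s<d+2$ when $d\ge2$.

The quantum version of the question goes back to de Gennes, Lafore and Millot [GLM]. One solves the Schrödinger equation with the adjacency operator as Hamiltonian. Interference can now stop the particle, and even the infinite cluster carries finitely supported eigenfunctions [KE]. There are two problems: to show that extended states exist, meaning absolutely continuous (a.c.) spectrum, and to find the law by which they spread.

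The first problem has been solved on various trees [Kl, FHS, AB]. A recent preprint [OAI] treats the weakly disordered Anderson model on $\mathbb Z^d$, $d\ge3$. For power law hopping, physicists predict extended states when $s<2d$, with Lévy-type spreading [Le, MF]. Von Soosten and Warzel [SW] proved continuity of the spectrum in a hierarchical Gaussian model, in the range corresponding to $s<3d/2$. Fan, Yang and Yin [FYY] showed that for Gaussian power law band matrices with $d=1$ and $1\le s\le2$, the localization length exceeds every power of the bandwidth.

For the second problem, limit laws are known when the disorder vanishes as time grows [ESY], when the bandwidth grows [YY], and when the medium is refreshed in time [KS]. We know of no earlier diffusive or stable limit law for a static medium at fixed disorder. Our main result is such a law.

Let $A$ be the adjacency operator of LRP. Fix $\gamma>0$, and put $H=\gamma A$ and $\psi_t=e^{-itH}\delta_0$. Let $\sigma=\sigma^{ac}+\sigma^s$ be the spectral measure of $\delta_0$, split into its a.c. and singular parts. Let
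$$g(E)=\lim_{\eta\downarrow0}\langle\delta_0,(H-E-i\eta)^{-1}\delta_0\rangle,$$
and let $g'$ be an independent copy of $g$. Define
$$\rho(E)=\frac1\pi\mathbb E\operatorname{Im}g(E),\qquad \mathcal T(a,c)=\frac{4\gamma^2\operatorname{Im}a\operatorname{Im}c}{|1-\gamma^2ac|^2},$$
$$K(E)=\frac{\beta\,\mathbb E\,\mathcal T(g(E),g'(E))}{2\pi\rho(E)}\int_{\mathbb R^d}\frac{1-\cos x_1}{|x|^s}\,dx .$$
We set $K=0$ where $\rho=0$. Note that $K>0$ for almost every $E$ with $\rho(E)>0$.

**Theorem 1.** *Let $d\ge1$ and $s\in(d,d+1)$, and assume (1.1). For every $\xi\in\mathbb R^d$, as $T\to\infty$,*
$$\sum_x|\psi_T(x)|^2e^{i\xi\cdot x/T^{1/\alpha}}\longrightarrow\sigma^s(\mathbb R)+\int e^{-K(E)|\xi|^\alpha}\sigma^{ac}(dE)$$
*in probability with respect to the environment.*

Thus an extended state of energy $E$ spreads according to an isotropic $\alpha$-stable law. The number $\mathcal T(g,g')$ is the probability of transmission through a long edge. It replaces the probability, in [CS], of crossing that edge an odd number of times. No average over time or environment is taken in Theorem 1. Unlike [CS], we obtain convergence in probability rather than almost surely, and we treat only the position at a single time.

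Theorem 1 makes no assumption on the spectrum. It shows that the particle moves on the scale $T^{1/\alpha}$ exactly when extended states exist. Our second theorem supplies them. Let $f>0$ be a continuous, even probability density on $\mathbb R^d$, asymptotic to a positive multiple of $|x|^{-s}$.

**Theorem 2.** *Let $d\ge1$, $s\in(d,2d)$ and $\kappa\in(0,1)$. There is $D_0$ such that the following holds for $D\ge D_0$ and all integers $W\ge W_0(D)$. If*
$$p(x)=DW^{-d}f(x/W),\qquad\gamma=D^{-1/2},$$
*then $\rho(E)>0$ for almost every $E\in[-2+\kappa,2-\kappa]$, this interval almost surely lies in the a.c. spectrum of $H$, and $\mathbb E\,\sigma^{ac}(\mathbb R)\ge1-\kappa$.*

The range of $s$ is the one predicted in physics, and it contains that of Theorem 1. For $d=1$ it is optimal up to the endpoint, since all clusters are finite when $s>2$. Our proof of Theorem 2 needs the spread-out form of $p$.

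Section 2 fixes notation and Section 3 outlines the proofs. Section 4 states three a priori results. Sections 5–7 derive Theorem 1 from them, and Sections 8 and 9 prove them. Section 10 proves Theorem 2.

## 2. Notation and Basic Objects

Let $\mu$ be the law of the configuration $\omega$, and let $\tau_x$ be the shifts. Almost surely $A$ is essentially self-adjoint on finitely supported vectors. This holds for every locally finite unimodular random graph [Bo, Proposition 2.2]. Let $P_{ac}$ and $P_s$ be the projections on the a.c. and singular subspaces. The resolvent $G=(H-E-i\eta)^{-1}$ is symmetric and satisfies the Ward identity
$$\operatorname{Im}G=\eta G^*G,\qquad\text{so that}\qquad\eta\sum_x|G_{x0}|^2=\operatorname{Im}G_{00}.\tag{2.1}$$

We use three classical facts about limits as $\eta\downarrow0$, each valid for almost every $E$.

- The entries of $G$ have finite limits.
- The Poisson transform $\int\eta\,|E'-E-i\eta|^{-2}\varsigma(dE')$ of a complex measure $\varsigma$ tends to $\pi$ times the density of its a.c. part.
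- An analytic self-map of the upper half-plane has a nonzero limit.

Convergence *in measure* refers to $dE\otimes\mu$ on bounded sets of energies.

A random operator $B$ is *covariant* if $B_{x+y,x'+y}(\omega)=B_{xx'}(\tau_y\omega)$. For shift invariant $F$ we have the mass transport identity $\mathbb E\sum_xF(0,x)=\mathbb E\sum_xF(x,0)$. In particular $\mathbb E(BC)_{00}=\mathbb E(CB)_{00}$ for bounded covariant $B,C$. The Abel mean of a bounded operator is
$$\langle B\rangle_\eta=2\eta\int_0^\infty e^{-2\eta t}e^{itH}Be^{-itH}dt=\frac\eta\pi\int G^*BG\,dE,$$
and it satisfies
$$i[H,\langle B\rangle_\eta]=2\eta(\langle B\rangle_\eta-B).\tag{2.2}$$

### 2.1 Opening an edge

Given $y\ne0$, a superscript $+$ refers to the configuration with $\{0,y\}$ opened. We work on the event that this edge is closed in $\omega$. Its complement has probability $p(y)$ and will be harmless.

Let $\iota$ be the matrix with columns $\delta_0,\delta_y$. Put $\mathbf g=\iota^*G\iota$, $a=G_{00}$ and $c=G_{yy}$. The resolvent identity gives
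$$G^+\iota=G\iota\,O,\qquad O=\Big(1+\gamma\begin{pmatrix}0&1\\1&0\end{pmatrix}\mathbf g\Big)^{-1}.\tag{2.3}$$
The *current* of a $2\times2$ matrix $R$ is $J(R)=i\gamma(R_{21}-R_{12})$. If $G_{0y}=0$, a direct computation shows that $J(O^*RO)$ equals
$$\mathcal J_{a,c}(R)=\frac{2\gamma^2(R_{22}\operatorname{Im}a-R_{11}\operatorname{Im}c)+i\gamma\big[(1-\gamma^2\bar ac)R_{21}-(1-\gamma^2a\bar c)R_{12}\big]}{|1-\gamma^2ac|^2}.\tag{2.4}$$
Since $|1-\gamma^2ac|^2=|1-\gamma^2\bar ac|^2+4\gamma^2\operatorname{Im}a\operatorname{Im}c$, we have $\mathcal T\le1$. The same identity gives
$$|\mathcal J_{a,c}(w^*Cw)|\le2\quad\text{whenever }\|C\|\le1\text{ and }w^*w=\operatorname{Im}\mathbf g.\tag{2.5}$$

## 3. Outline of the Proof

Two observations come from [CS]. When $\alpha<1$, short edges do not contribute to the displacement, even in absolute value. Also, the far end of a long edge lies in a fresh environment. A quantum particle has no trajectory to explore, so we use these observations in the continuity equation instead of in a coupling.

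That equation expresses the change in a slowly varying observable as a sum of currents through long edges. Section 5 proves Landauer's formula for each of these. The current at energy $E$ is $\mathcal T/2\pi$ times the difference between the occupations of the two ends.

To close the equation, the occupation of a site must depend only on the energy, and not on the nearby environment. We prove this by a version of Hopf's argument from ergodic theory. A conserved quantity can be read from outgoing waves or from incoming waves. The two readings give opposite currents through a long edge, so the occupations at its ends agree. This is a form of quantum ergodicity; compare [AS] for tree-like graphs. To obtain a quenched limit, we run the whole argument with a test function that depends on the environment.

For Theorem 2 we attach sparse absorbers, or probes, to a box, as in [Bü]. The aim is to make them ever sparser while keeping the Green function away from the real axis. If a large box has this property, then the long edges from a sub-box into it behave like probes. When $s<2d$ they are numerous enough that further probes in the sub-box make no difference. This gives an induction on scales in the spirit of [NS]. At the first scale the graph is locally a tree, and we use the hyperbolic contraction of [FHS, AB].

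## 4. A Priori Estimates

The next two lemmas are proved in Section 9.

**Lemma 4.1 (Distant sites decouple).** *As $|y|\to\infty$, $G_{0y}(E+i\eta)\to0$ in measure, uniformly in $\eta\in[0,1]$.*

Since $\mu$ is mixing, $a$ and $c$ become independent as $|y|\to\infty$. Moreover $1-\gamma^2gg'\neq0$ almost everywhere, because $\gamma^2g'-1/g$ is the boundary value of an analytic self-map of the half-plane. Hence $O$, $O^{-1}$ and the coefficients in (2.4) are tight as $|y|\to\infty$, uniformly in $\eta\in[0,1]$.

**Lemma 4.2 (The wave avoids small sets).** *Fix $C_0$. Let $q_x\in[0,4]$ be random variables, not depending on $E$, with $\sum_xq_x\le C_0/\eta$. Then $\eta\sum_xq_x|G_{x0}(E+i\eta)|^2\to0$ in measure as $\eta\to0$, uniformly in $q$.*

### 4.1 Ergodic estimate

The following is proved in Section 8.

**Proposition 4.3.** *Let $\mathcal B$ be a covariant contraction commuting with $H$. There is a deterministic function $\mathsf n$, with $|\mathsf n|\le1$, such that the a.c. part of the spectral measure $\langle\delta_0,\mathcal B\,1_{dE}(H)\delta_0\rangle$ is $\mathsf n(E)\sigma^{ac}(dE)$.*

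## 5. The Current Through a Long Edge

Fix $\xi\ne0$ and $\lambda>0$. Put $k=\xi T^{-1/\alpha}$ and $2\eta=\lambda/T$, and let $U$ be multiplication by $e^{ik\cdot x}$. Since $\alpha<1$,
$$\sum_yp(y)\min(1,|k||y|)\asymp|k|^\alpha\asymp1/T.\tag{5.1}$$
Let $\mathsf p$ be the probability measure proportional to these summands. Then $\max_y\mathsf p(y)\to0$ as $T\to\infty$.

A *test field* is a multiplication operator $b_x=b_0\circ\tau_x$, possibly depending on $T$, such that
$$|b_0|\le1,\qquad\sum_x|b_x^+-b_x|^2\le C_0/\eta\quad\text{for every }y.$$
Put $\mathcal A=\langle bU\rangle_\eta$. Let $P=h(H)P_{ac}$, with $h$ real, continuous, compactly supported and bounded by $1$. We also allow $P=P_s$, in which case we set $h=0$.

For $\varepsilon>0$ let $z_1=E+i\varepsilon$, and define the outgoing wave packets and their occupations by
$$w_x=\sqrt\varepsilon\,G(z_1)\delta_x,\qquad w=(w_0,w_y),\qquad\mathsf n_x=\langle w_x,\mathcal Aw_x\rangle/\|w_x\|^2.$$
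In this section and the next, $\mathbf g,a,c,O$ are evaluated at $z_1$ unless another argument is shown.

**Proposition 5.1.** *As $T\to\infty$ and then $\varepsilon\to0$,*
$$\sum_y\mathsf p(y)\Big|\mathbb EJ(\iota^*P^+\mathcal A^+\iota)-\frac1{2\pi}\int h(E)\,\mathbb E\big[\mathcal T(a,c)(\mathsf n_y-\mathsf n_0)\big]dE\Big|\to0.$$

*Proof.* Let $y$ have law $\mathsf p$, and let $E$ be uniform on a large interval $[-M,M]$. Call a quantity *negligible* if it tends to $0$ in probability in the stated double limit.

The contraction $C=P^+\mathcal A^+$ satisfies $\|[H^+,C]\|\le4\eta$ by (2.2). It is therefore within $2\eta/\varepsilon$ of its Abel mean of parameter $\varepsilon$. Thus
$$J(\iota^*C\iota)=\frac1\pi\int J(w^{+*}Cw^+)\,dE+O(\eta/\varepsilon).$$
The integrand is at most $\gamma\operatorname{tr}\operatorname{Im}\mathbf g^+\le2\gamma/\varepsilon$. The spectral measures of $\delta_0$ and $\delta_y$ have second moments of bounded expectation, so energies $|E|>M$ contribute $O(1/M)$ in mean.

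On $[-M,M]$ we have $w^+=wO$ and $G_{0y}\to0$. At fixed $\varepsilon$, bounded convergence lets us replace the integrand by $\mathcal J_{a,c}(w^*Cw)$. By (2.4) and (2.5), it now suffices to show that
$$w^*Cw-h(E)\operatorname{diag}(\mathsf n_0\operatorname{Im}a,\ \mathsf n_y\operatorname{Im}c)$$
is negligible. Since $O^{\pm1}$ are tight, this holds if the following are negligible:

1. the off-diagonal entries of $w^*\mathcal Aw$;
2. $(h(H^+)-h(E))w^+$;
3. $P_s^+w^+$;
4. $w^{+*}\mathcal A^+w^+-O^*w^*\mathcal AwO$.

The entries in (1) have squares summing over $y$ to at most $2\varepsilon^{-2}$, and $\max\mathsf p\to0$. For (2), integrate the squared norm over $E$ and use the uniform continuity of $h$.

For (3) and (4), let $\eta'$ be $0$ or $\eta$. Let $z=E'+i\eta'$, where $E'$ is Cauchy with center $E$ and width $\varepsilon-\eta'$. Write $\mathbb E'$ for the average over $E'$. Then $\mathbf g(z)-\mathbf g(z_1)$ is negligible. For the off-diagonal entry this is Lemma 4.1. For the diagonal entries it follows from the existence of boundary values and the continuity of translation in measure. Hence $O(z)-O(z_1)$ and $\mathbf g^+(z)-\mathbf g^+(z_1)$ are negligible too.

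Take $\eta'=0$. Up to a negligible error,
$$\|P_{ac}^+w^+\|_{HS}^2=\mathbb E'\operatorname{tr}\operatorname{Im}\mathbf g^+(z)\ge\operatorname{tr}\operatorname{Im}\mathbf g^+(z_1)=\|w^+\|_{HS}^2.$$
This proves (3).

Now take $\eta'=\eta$ and $v=\sqrt\eta\,G(z)\iota$. Insert $G(z)G(z_1)=(G(z)-G(z_1))/(z-z_1)$ in the formula for the Abel mean. The terms containing $G(z_1)$ vanish as $\eta\to0$. So (4) equals, up to a negligible error,
$$\mathbb E'\big[O(z)^*v^*b^+Uv\,O(z)-O^*v^*bUv\,O\big].$$
By Lemma 4.2, applied at $0$ and at $y$ with $q_x=|b_x^+-b_x|^2$, the matrix $(b^+-b)v$ is negligible. The bracket is therefore negligible. Its norm is at most
$$\operatorname{tr}\operatorname{Im}\mathbf g^+(z)+\|O\|^2\operatorname{tr}\operatorname{Im}\mathbf g(z).$$
Let $Y(z)\ge0$ be either trace. By harmonicity $\mathbb E'Y(z)=Y(z_1)$. Hence $\mathbb E'|Y(z)-Y(z_1)|=2\mathbb E'(Y(z_1)-Y(z))_+$, which is negligible. Dominated convergence now applies to $\mathbb E'$ and proves (4). ∎

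## 6. The Limiting Equation

Put
$$L=\sigma^s(\mathbb R)+\int\frac\lambda{\lambda+K(E)|\xi|^\alpha}\,\sigma^{ac}(dE).$$

**Proposition 6.1.** *For any test fields, $\mathbb E\mathcal A_{00}-\mathbb E[b_0L]\to0$ as $T\to\infty$.*

*Proof.* Pass to a subsequence along which $b_0\to\bar b$ weakly in $L^2(\mu)$, and $\mathcal A\to\mathcal B$ weakly as operators on $L^2(\mu;\ell^2)$. The limit $\mathcal B$ is a random contraction. It is covariant because $k\to0$, and it commutes with $H$ by (2.2). Let $\mathsf n$ be given by Proposition 4.3.

Multiply (2.2) by $P$ and take the expected entry at the origin:
$$\frac\lambda T\,\mathbb E\big[(P\mathcal A)_{00}-P_{00}b_0\big]=\sum_yp(y)j_y,\qquad j_y=\mathbb EJ(\iota^*P^+\mathcal A^+\iota).$$
A shift by $y$ multiplies $\mathcal A$ by $e^{ik\cdot y}$, so $j_{-y}=-e^{-ik\cdot y}j_y$. The right side thus equals $\frac12\sum_yp(y)(1-e^{-ik\cdot y})j_y$. By (5.1), these weights are $O(\mathsf p(y)/T)$, and we may apply Proposition 5.1.

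Shifting the term containing $\mathsf n_y$ back to the origin, we obtain, up to an error $o(1/T)$ in the double limit,
$$-\frac1{2\pi}\int h(E)\,\mathbb E\Big[\mathsf n_0\sum_yp(y)(1-e^{-ik\cdot y})\,\mathcal T(G_{00},G_{yy})\Big]dE.$$
By mixing and a second moment computation, $\mathcal T(G_{00},G_{yy})$ may be replaced by its average over an independent copy of $G_{yy}$. Also
$$T\sum_yp(y)(1-e^{-ik\cdot y})\to\beta|\xi|^\alpha\int(1-\cos x_1)|x|^{-s}dx.$$
As $T\to\infty$, $\mathsf n_0$ converges weakly to $\langle w_0,\mathcal Bw_0\rangle/\|w_0\|^2$. As $\varepsilon\to0$, this ratio tends to $\mathsf n(E)$ where $\operatorname{Im}g>0$. Elsewhere the factor $\mathcal T$ tends to $0$. Therefore
$$\lambda\,\mathbb E\big[(P\mathcal B)_{00}-P_{00}\bar b\big]=-|\xi|^\alpha\int hK\mathsf n\rho\,dE.$$

Taking $P=P_s$ gives $\mathbb E(P_s\mathcal B)_{00}=\mathbb E[\bar b\,\sigma^s(\mathbb R)]$. Taking $P=h(H)P_{ac}$ for all $h$ gives
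$$(\lambda+K|\xi|^\alpha)\,\mathsf n\rho=\frac\lambda\pi\,\mathbb E[\bar b\operatorname{Im}g].$$
Hence $\mathbb E\mathcal B_{00}=\mathbb E(P_s\mathcal B)_{00}+\int\mathsf n\rho\,dE=\mathbb E[\bar bL]$. ∎

## 7. Proof of Theorem 1

Let $\phi(t)=\langle\psi_t,U\psi_t\rangle$, and let $X_T=(\langle U\rangle_\eta)_{00}$ be its Abel mean. The kernel $|e^{-itH}(x,x')|^2$ is symmetric. So mass transport gives $\mathbb E[b_0\overline{X_T}]=\mathbb E\mathcal A_{00}$ for any test field.

A function of finitely many edges, bounded by $1$, defines a test field. Proposition 6.1 then shows that $X_T\to L$ weakly in $L^2(\mu)$.

The choice $b_0=X_T$ also defines a test field. Indeed, Duhamel's formula bounds the trace norm of $e^{-itH^+}-e^{-itH}$ by $2\gamma t$. Its squared Hilbert–Schmidt norm is thus at most $4\gamma t$, and
$$\sum_x|b_x^+-b_x|^2\le\|\langle U\rangle_\eta^+-\langle U\rangle_\eta\|_{HS}^2\le C/\eta.$$
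Proposition 6.1 gives $\mathbb E|X_T|^2\to\mathbb EL^2$. Hence $X_T\to L$ in $L^2(\mu)$.

It remains to remove the average over time. The Schrödinger equation gives
$$|\phi'(t)|\le\gamma\sum_x|\psi_t(x)|^2\sum_{x'}\omega_{xx'}|1-e^{ik\cdot(x-x')}|.$$
By mass transport and (5.1), $\mathbb E|\phi'(t)|\le C/T$. So the maps
$$u\mapsto\phi(uT)-\sigma^s(\mathbb R)-\int e^{-uK|\xi|^\alpha}d\sigma^{ac}$$
from $[0,\infty)$ to $L^1(\mu)$ are bounded and equicontinuous. We have shown that their Laplace transforms tend to $0$ for each $\lambda>0$. Exponentials span a dense subspace of $L^1(0,\infty)$, so the averages of these maps over any interval $[1,1+\delta]$ tend to $0$. Equicontinuity gives convergence at $u=1$. ∎

## 8. Ergodic Theory

We prove Proposition 4.3. Fix $y$ with $p(y)>0$, and let $w=\sqrt\varepsilon\,G(E+i\varepsilon)\iota$. Its complex conjugate $\bar w$ is a pair of incoming packets.

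**Lemma 8.1.** *As $\varepsilon\to0$, both $(\mathcal B^+-\mathcal B)w$ and $(\mathcal B^+-\mathcal B)\bar w$ tend to $0$ in measure.*

*Proof.* For $|x-x'|\le\ell$, let $\mathcal B^\ell_{xx'}$ be the conditional expectation of $\mathcal B_{xx'}$ given the edges inside the ball of radius $\ell$ about $x$. Set the other entries to $0$. Then $\mathcal C=\mathcal B-\mathcal B^\ell$ is bounded and covariant, and $\mathbb E\|\mathcal C\delta_0\|^2\to0$ as $\ell\to\infty$. By mass transport, for every $\varepsilon$,
$$\mathbb E\int\|\mathcal Cw\|_{HS}^2\,dE=2\pi\,\mathbb E\|\mathcal C\delta_0\|^2.$$
The same bound holds for $\mathcal C^+w^+$ up to a factor $1/p(y)$. Moreover $w=w^+O^{-1}$, and $O^{-1}$ has a finite limit. Finally $(\mathcal B^\ell)^+-\mathcal B^\ell$ has finitely many nonzero entries, and each coordinate of $w$ tends to $0$. The proof for $\bar w$ is the same. ∎

*Proof of Proposition 4.3.* Since $\mathcal B$ commutes with $H$, the matrices $w^*\mathcal Bw$ and $\bar w^*\mathcal B\bar w$ are equal. They are Poisson transforms, and so they converge almost everywhere to a matrix $R$. We index $R$ by $0,y$, and note that $|R_{xx'}|^2\le\operatorname{Im}G_{xx}\operatorname{Im}G_{x'x'}$. From now on all resolvents are evaluated at $E+i0$.

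By (2.3) and Lemma 8.1, $R^+=O^*RO$ and also $R^+=\bar O^*R\bar O$. Take currents and let $|y|\to\infty$. Lemma 4.1 gives $\mathcal J_{a,c}(R)-\mathcal J_{\bar a,\bar c}(R)\to0$ in measure. By (2.4), this means that
$$2(R_{yy}\operatorname{Im}a-R_{00}\operatorname{Im}c)-\gamma\operatorname{Im}(a\bar c)(R_{0y}+R_{y0})\to0.\tag{8.1}$$
Multiply by $\varphi_1(E,\omega)\varphi_2(E,\tau_y\omega)$, where the $\varphi_i$ are bounded and supported on $\{|E|,|g|\le M\}$. Then integrate over $E$ and $\omega$.

We claim that the last term of (8.1) contributes nothing in the limit. The factor $\operatorname{Im}(a\bar c)$ is a sum of two products and can be absorbed into the $\varphi_i$. The forms
$$(\varphi_1,\varphi_2)\mapsto\mathbb E\int R_{0y}\,\varphi_1\,(\varphi_2\circ\tau_y)\,dE$$
are bounded on $L^2(\operatorname{Im}g\,dE\,d\mu)$, uniformly in $y$. So it suffices to take $\varphi_i=h_i(E)F_i(\omega)$ with bounded factors. The form then equals
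$$\pi\,\mathbb E\big[F_1\,(F_2\circ\tau_y)\,\big((h_1h_2)(H)P_{ac}\mathcal B\big)_{0y}\big].$$
This tends to $0$, because the rows of a bounded operator are square summable. The term $R_{y0}$ is treated in the same way.

By mixing, the first term of (8.1) factorizes in the limit. As $\varphi_1,\varphi_2$ are arbitrary,
$$R_{00}(\omega')\operatorname{Im}g(\omega)=R_{00}(\omega)\operatorname{Im}g(\omega')$$
for almost every $(E,\omega,\omega')$. Integrating over $\omega'$ gives $R_{00}=\mathsf n(E)\operatorname{Im}g$, with $\mathsf n=\mathbb ER_{00}/\mathbb E\operatorname{Im}g$ (and $\mathsf n=0$ where $\rho=0$). ∎

## 9. Bounds on the Green Function

*Proof of Lemma 4.1.* The functions $G_{00}(\cdot+i\eta)$, $\eta\in[0,1]$, form a compact family for convergence in measure. They can therefore be approximated, uniformly in $\eta$, by functions of $E$ and finitely many edges. Let $\omega^y$ be $\omega$ with all edges at $y$ closed. Its law has density at most $\prod_x(1-p(x))^{-1}<\infty$. For distant $y$, the approximating functions agree on $\omega$ and $\omega^y$. Hence
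$$G_{0y}^2/G_{yy}=G_{00}(\omega)-G_{00}(\omega^y)\to0$$
in measure, uniformly in $\eta$. Since $G_{yy}$ is tight, the lemma follows. ∎

*Proof of Lemma 4.2.* Since $\eta\|GP_s\delta_0\|^2\to0$ almost everywhere, we may replace $G$ by $GP_{ac}$. Put $Q=\operatorname{Im}(GP_{ac})$. Each entry of $GP_{ac}$ is the Cauchy transform of a real measure, so $\int|(GP_{ac})_{x0}|^2dE=2\int Q_{x0}^2\,dE$. It suffices to show that
$$\mathbb E\int\eta\sum_xq_xQ_{x0}^2\,dE\to0.\tag{9.1}$$
We have $\eta\sum_xQ_{x0}^2\le Q_{00}$, and $Q_{00}$ converges in $L^1(dE\otimes\mu)$.

Call $x$ *good* if $M^{-1}\le|E|\le M$, $|G_{xx}|\le M$ and $\operatorname{Im}G_{xx}-Q_{xx}\le\delta$, and if there is an isolated vertex $x'\neq x$ with $|x'-x|\le M$ and $p(x'-x)>0$. By mass transport, the terms of (9.1) in which $0$ or $x$ is not good contribute at most
$$8\,\mathbb E\int Q_{00}1\{0\text{ not good}\}\,dE.$$
Its limit superior as $\eta\to0$ is small for large $M$, whatever the value of $\delta>0$.

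If $0$ and $x$ are good, then $|Q_{x0}|\le\min(M,|G_{x0}|+\delta)$. The terms with $|G_{x0}|\le\delta$ contribute at most $8MC_0\delta^2$. Let $\mathcal N$ be the number of remaining terms. It remains to prove that $\eta\,\mathbb E\int\mathcal N\,dE\to0$ for fixed $M$ and $\delta$.

For each such $x$, open the edge $xx'$ and call the result $\omega'$. With $z=E+i\eta$,
$$G'_{0x}=\frac{G_{0x}}{1+\gamma^2G_{xx}/z},\qquad G'_{00}-G_{00}=-\frac{\gamma^2}zG_{0x}G'_{0x}.$$
So there is $c=c(M,\delta)>0$ with $|G'_{00}-G_{00}|\ge2c$ and $|G'_{0x}|^2\ge c|G'_{00}|$.

Choose a function $\tilde g$ of $E$ and finitely many edges such that
$$\mathcal S=\{|E|\le M,\ |G_{00}-\tilde g|\ge c\}$$
has measure at most $\delta'$ for all small $\eta$. For all but boundedly many $x$, either $\omega\in\mathcal S$ or $\omega'\in\mathcal S$. By (2.1), each $\omega$ gives $O(1/\eta)$ pairs $(x,x')$, and each $\omega'$ arises from $O(1/\eta)$ pairs. Opening $xx'$ changes probabilities by a bounded factor. Hence $\eta\,\mathbb E\int\mathcal N\,dE\le C\delta'+O(\eta)$, where $C$ does not depend on $\delta'$. ∎

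## 10. Proof of Theorem 2

This section is independent of Sections 4–9. Let $|E|\le2-\kappa$ and $m=(-E+i\sqrt{4-E^2})/2$. Then $|m|=1$ and $m=-1/(E+m)$.

Let $\mathbb S$ be the closed upper half-plane together with $\infty$. We use the metric
$$\mathsf d(g,g')=|\hat g-\hat g'|=\frac{|g-g'|}{|g+i||g'+i|}\le1,\qquad\hat g=\frac g{1-ig}.$$
It is invariant under $g\mapsto-1/g$. Translation by a finite $z\in\mathbb S$ distorts it by a factor of at most $(1+|z|)^2$. Fix $\delta_*=\delta_*(\kappa)>0$ such that $\mathsf d(g,m)\le12\delta_*$ forces $|g|\le2$ and $\operatorname{Im}g\ge\frac12\operatorname{Im}m$.

### 10.1 Probes

A finite complex symmetric matrix $M$ is *dissipative* if $\Gamma=-\operatorname{Im}M$ is diagonal and positive. Its inverse $G$ satisfies $\operatorname{Im}G=G^*\Gamma G$. Consequently
$$\|S^*GS\|\le1\quad\text{whenever }SS^*\le\Gamma.\tag{10.1}$$
A *probe* at $y$ adds $1$ to $\Gamma_{yy}$. We write $G^Y$ for the inverse with probes at a multiset $Y$. Then
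$$G^y_{xx'}=G_{xx'}+\frac{iG_{xy}G_{yx'}}{1-iG_{yy}},\qquad G^y_{yy}=\hat G_{yy}.$$
Put $\chi_{xy}(G)=|G_{xy}|^2/(\operatorname{Im}G_{xx}+|G_{xy}|^2)$.

**Lemma 10.1.** *Let $Y$ be a uniform Poisson process on a set $B$ with mean size $r\ge1$. Let $y$ be an independent uniform point of $B$. For fixed dissipative matrices, the following hold.*

(a) *If $M_1-M_2$ has rank at most $\ell$, then $\mathbb E\,\mathsf d(G^Y_{1,yy},G^Y_{2,yy})\le2\ell/r$.*

(b) *For any $x$ and $\Theta>0$, $\mathbb E\big[\chi_{xy}(G^Y)1\{|G^Y_{yy}|\le\Theta\}\big]\le(1+\Theta)^2/r$.*

(c) *The variable $\varphi(Y)=\mathbb E_y\mathsf d(G^Y_{yy},m)$ has variance at most $13/r$.*

*Proof.* We use the Mecke formula $\mathbb E\sum_{y\in Y}F(y,Y)=r\,\mathbb EF(y,Y+y)$.

(a) By (10.1), the $Y\times Y$ block of $G_1^Y-G_2^Y$ has norm at most $2$. Its rank is at most $\ell$. So its diagonal entries have absolute sum at most $2\ell$.

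(b) We have $\sum_{y\in Y}|G^Y_{xy}|^2\le\operatorname{Im}G^Y_{xx}$. Also $G^{Y+y}_{xy}=G^Y_{xy}/(1-iG^Y_{yy})$ and $\operatorname{Im}G^{Y+y}_{xx}\le\operatorname{Im}G^Y_{xx}+|G^Y_{xy}|^2$.

(c) The variable $\tilde\varphi=r^{-1}\sum_{y\in Y}|G^Y_{yy}-\hat m|$ has the same mean as $\varphi$. Adding a point changes it by at most $3/r$. The Poisson Poincaré inequality [LP] gives $\operatorname{Var}\tilde\varphi\le9/r$. The two-point Mecke formula and (a) give $\mathbb E\varphi^2\le\mathbb E\tilde\varphi^2+4/r$. ∎

To *add the edge* $(u,y)$ is to add $\gamma(\delta_u\delta_y^*+\delta_y\delta_u^*)$ to $M$.

**Lemma 10.2.** *Let $u\neq y$, and let $Z,Z^+$ be the values of $-1/G_{uu}$ before and after adding $(u,y)$. Then*
$$\mathsf d(Z^+,Z+\gamma^2G_{yy})\le9(1+|G_{yy}|)\,\chi_{uy}^{1/2}.$$

*Proof.* By (2.3), $Z^+=(1+\gamma G_{uy})^2Z+\gamma^2G_{yy}$. We may assume $\chi_{uy}\le1/2$, so that $|G_{uy}|^2\le2\chi_{uy}/|Z|$. The two points then differ by at most $3\chi_{uy}^{1/2}(1+|Z|)$. Finally, $1+|Z|\le(3+|G_{yy}|)\,|Z+\gamma^2G_{yy}+i|$. ∎

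### 10.2 Long edges as probes

Fix a dissipative matrix $M$, sets of indices $B\subset B'$, and a multiset $X$ of at most $\ell$ indices. Suppose $1\le\ell\le n\le r\le|B'|$. We define three inverses.

- $G^0$ has Poisson probes $Y$ of mean size $r$ in $B'$.
- $G^1$ has, in addition, $n$ independent uniform edges $(u_j,y_j)\in B\times B'$.
- $G^2$ has, in addition to these, probes at $X$.

Let $\mathcal G=\{y\in B':\mathsf d(G^0_{yy},m)\le12\delta_*\}$.

**Proposition 10.3.** *For an independent uniform $u\in B$,*
$$\mathbb E\Big[\mathsf d(G^1_{uu},G^2_{uu})\frac{|\mathcal G|}{|B'|}\Big]\le C(D,\kappa)\Big(\frac\ell n+\frac nr\Big)^{1/4}.$$

*Proof.* Let $y$ be uniform in $B'$, and add one more edge $(u_0,y_0)=(u,y)$. Call the resulting inverses $G^{1+},G^{2+}$, and put $R=G^{1+}-G^{2+}$.

Let $\Gamma$ be the damping of $G^0$, and put $v_x=\Gamma^{1/2}G^0\delta_x$. Then $\langle v_x,v_{x'}\rangle=\operatorname{Im}G^0_{xx'}$. Define
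$$\mathcal Q=|B'|^{-1}\sum_{y\in\mathcal G}v_yv_y^*,\qquad q=\operatorname{tr}\mathcal Q^2.$$
For $y,y'\in\mathcal G$ we have $|\langle v_y,v_{y'}\rangle|^2\le6\chi_{y'y}(G^0)$. So Lemma 10.1(b) gives $\mathbb Eq\le C/r$.

We use the distance of a vector to the span of the others, as in [RV]. Let $\xi$ be the component of $v_y$ orthogonal to all $v_x$ with $x\in X\cup\{u_0,\dots,u_n,y_1,\dots,y_n\}$. This span has dimension at most $4n$ and does not depend on $y$. Hence, given $Y$,
$$\mathbb E\big[\|v_y-\xi\|^21\{y\in\mathcal G\}\big]\le(4nq)^{1/2}.\tag{10.2}$$

A vector $\psi$ in the range of $R$ is $G^{1+}$ applied to a vector supported on $X$. For suitable coefficients $c_x$ it therefore satisfies
$$\Gamma^{1/2}\psi=-\gamma\sum_{j=0}^n\big(\psi(u_j)v_{y_j}+\psi(y_j)v_{u_j}\big)+\sum_{x\in X}c_xv_x.$$
Thus $\langle\xi,\Gamma^{1/2}\psi\rangle=-\gamma\|\xi\|^2\psi(u)$. Since $R$ is symmetric, we may apply this on both sides:
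$$\gamma^2\|\xi\|^4R_{uu}=\xi^*\,\Gamma^{1/2}R\Gamma^{1/2}\,\bar\xi.$$
The middle matrix has rank at most $\ell$, and norm at most $2$ by (10.1). Let $\Pi$ be the projection on its range. On $\{y\in\mathcal G\}$ the norm $\|v_y\|$ is bounded below, so
$$\mathsf d(G^{1+}_{uu},G^{2+}_{uu})\le C\big(\|\Pi v_y\|+\|v_y-\xi\|\big).$$
Put $\mathcal V=\sum_{j:\,y_j\in\mathcal G}v_{y_j}v_{y_j}^*$. The $n+1$ edges are exchangeable. Hence, given $Y$,
$$\mathbb E\big[\|\Pi v_y\|^21\{y\in\mathcal G\}\big]=\frac{\mathbb E\operatorname{tr}\Pi\mathcal V}{n+1}\le\frac{\sqrt\ell\,\mathbb E\|\mathcal V\|_{HS}}{n+1}\le\Big(\frac{4\ell}n+\ell q\Big)^{1/2}.$$
With (10.2), this bounds $\mathbb E[\mathsf d(G^{1+}_{uu},G^{2+}_{uu})1\{y\in\mathcal G\}]$ by the right side of the proposition.

We now remove the extra edge. For $i=1,2$, Lemma 10.1(a) gives $\mathbb E\,\mathsf d(G^i_{yy},G^0_{yy})\le6n/r$. Put $Z^i=-1/G^i_{uu}$. Lemma 10.1(b) with $\Theta=3$ and Lemma 10.2 give
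$$\mathbb E\big[\mathsf d(Z^{i+},Z^i+\gamma^2G^0_{yy})1\{y\in\mathcal G\}\big]\le C(n/r+r^{-1/2}).$$
Here the event $u=y$, of probability at most $1/r$, is included in the error. Translation by $\gamma^2G^0_{yy}$ has bounded distortion when $y\in\mathcal G$. Averaging over $y$ completes the proof. ∎

### 10.3 Induction on scales

Since $s<2d$, we can choose $\zeta\in(0,1)$ with $2\zeta+\alpha(1+\zeta)<d$. Given a large integer $N_0$, put
$$N_{k+1}=N_k\lceil N_k^\zeta\rceil,\qquad r_k=W^dN_k^\zeta.$$
A *setting at level $k$* consists of a cube $B$ of side $N_kW$, a finite set $\Lambda\supset B$, an energy $E$, a number $\eta\in(0,1/W]$, and a diagonal matrix $\Gamma\ge\eta$ equal to $\eta$ on $B$. Let $M(\omega)=\gamma A|_\Lambda-E-i\Gamma$. With $Y$ and $y$ as in Lemma 10.1, define
$$F_r(\omega)=\mathbb E_{Y,y}\,\mathsf d(G^Y_{yy}(\omega),m).$$
By Lemma 10.1(a), flipping an edge changes $F_r$ by at most $4/r$. Likewise $|F_r-F_{r'}|\le2(r'-r)/r$ for $r'\ge r$.

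A *$\theta$-tilt* is a probability measure on configurations in $\Lambda$ proportional to $e^V\mu$, where flipping an edge changes $V$ by at most $\theta$. Let $\delta_k$ be the supremum of $\mathbb EF_{r_k}$ over all settings at level $k$ and all $(1/r_k)$-tilts.

**Proposition 10.4.** *If $N_0$ is large enough, depending on $D$, and $\delta_k\le\delta_*$, then $\delta_{k+1}\le\delta_k+N_k^{-\zeta^2/10}$.*

*Proof.* Fix a setting at level $k+1$ with cube $B'$, and partition $B'$ into cubes $B$ of side $N_kW$. Put
$$N=N_k,\qquad\epsilon=N^{-\zeta^2/2},\qquad n=r_k/\epsilon,\qquad\lambda=\log^2N.$$
Then $n\le\epsilon r_{k+1}$. Choose intensities
$$r_k|B'|/|B|=r^{(0)}>\dots>r^{(J)}=r_{k+1}$$
with successive ratios at most $1+\delta_*/2$ and $J\le C\log N$. Let $\theta_j=(1+4\lambda(J-j))/r_{k+1}$. We prove by induction on $j$ that
$$\mathbb EF_{r^{(j)}}\le\delta_k+\epsilon^{1/5}\quad\text{under every }\theta_j\text{-tilt}.\tag{10.3}$$

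For $j=0$, condition on the probes outside a sub-cube $B$. This gives a setting at level $k$, and $\theta_0\le1/r_k$. So (10.3) holds.

Let $j\ge1$ and $r=r^{(j)}$, and let $\mathbb P$ be a $\theta_j$-tilt. We use Herbst's argument. Tilting $\mathbb P$ by $\exp(uF_{r^{(j-1)}})$ with $0\le u\le\lambda$ gives a $\theta_{j-1}$-tilt. So the logarithmic moment generating function of $F_{r^{(j-1)}}$ has derivative at most $2\delta_*$ on $[0,\lambda]$. Hence
$$\mathbb P(F_r>4\delta_*)\le\mathbb P(F_{r^{(j-1)}}>3\delta_*)\le e^{-\lambda\delta_*}\le\epsilon.\tag{10.4}$$

Fix a sub-cube $B$. By the choice of $\zeta$, $n/(|B||B'|)$ is much smaller than $p(u-y)$ for all distinct $u,y\in B'$. So under $\mu$, the configuration $\omega$ is the union of a product configuration $\omega^0$ and an independent uniform Poisson process of edges in $B\times B'$. The number $n'$ of these edges has mean $n$.

Under $\mathbb P$, replace the weight $e^{V(\omega)}$ by $e^{V(\omega^0)}$. This restores the independence. Since $|V(\omega)-V(\omega^0)|\le\theta_jn'$, it costs at most $Cn\theta_j\le C\epsilon\log^3N$ in total variation.

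Let $Y$ be the probes of mean size $r$ in $B'$. Let $X$ be an independent Poisson process in $B$ which brings the mean number of probes in $B$ up to $r_k$. Outside an event of probability $C\epsilon\log^3N$, the following hold.

- We have $n/2\le n'\le2n$ and $|X|\le2r_k$.
- The added edges are distinct, are not loops, and are not in $\omega^0$. The expected number of violations is $O(Dn/|B'|)$.
- We have $F_r(\omega^0)\le5\delta_*$, by (10.4).
- The set $\mathcal G$ defined by $M(\omega^0)$ has at least $|B'|/2$ points. Indeed $\varphi(Y)\le6\delta_*$ by Lemma 10.1(c), and Markov's inequality applies.

Apply Proposition 10.3 given $\omega^0$, $X$ and $n'$. For uniform $u\in B$ we obtain, under $\mathbb P$,
$$\mathbb E\,\mathsf d(G^Y_{uu},G^{Y+X}_{uu})\le C\epsilon^{1/4}.$$
Conditioning on the probes outside $B$ gives $\mathbb E\,\mathsf d(G^{Y+X}_{uu},m)\le\delta_k$. Averaging over $B$ proves (10.3). The case $j=J$ is the proposition. ∎

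**Proposition 10.5.** *For every $\delta>0$ there is $D_0$ such that $\limsup_{W\to\infty}\delta_0\le\delta$ whenever $D\ge D_0$ and $N_0$ is large enough, depending on $D$.*

We prove this in the next subsection.

*Proof of Theorem 2.* Given a small $\delta>0$, the two propositions yield $D$, $N_0$ and $W$, chosen in that order, for which $\delta_k\le\delta$ at every level.

Take the measure $\mu$ itself and $\Gamma=\eta$. Removing the probes changes the mean of $|G_{yy}-m|$, and likewise that of $\mathsf d(G_{yy},m)$, by at most $2r_k/(\eta|B|)$. Let $\Lambda\uparrow\mathbb Z^d$, using strong resolvent convergence and stationarity. Then let $k\to\infty$. We obtain
$$\mathbb E\,\mathsf d(G_{00}(E+i\eta),m)\le\delta\qquad\text{for all }0<\eta\le1/W.$$
Letting $\eta\to0$ gives $\pi\rho(E)\ge\operatorname{Im}m-C\delta$ for almost every $|E|\le2-\kappa$. The semicircle density $\operatorname{Im}m/\pi$ has mass greater than $1-\kappa$ on this interval. This proves the claims about $\rho$ and $\sigma^{ac}$.

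By ergodicity, for almost every such $E$ there is almost surely an $x$ with $\operatorname{Im}G_{xx}(E+i0)>0$. Fubini's theorem gives the claim about the spectrum. ∎

### 10.4 The initial scale

Write $N=N_0$ and $Q=[0,N]^d$. The mean number of probes per site is $\vartheta=N^{\zeta-d}$, and we may assume $\vartheta\le1/D$.

Let $W\to\infty$ along settings and tilts that attain the limit superior, with $B=[0,NW)^d$. Along a subsequence, $E$ converges and
$$\Xi_W=W^{-d}\sum_{y\in B}\delta_{(y/W,\,G^Y_{yy})}$$
converges in law to a random measure $dx\,\nu_x(dg)$ on $Q\times\mathbb S$. Put $\bar\nu_x=\int_Qf(x-y)\nu_y\,dy$. Fix $\Theta$ such that the limit almost surely does not charge $\{|g|=\Theta\}$. We take it larger than all the thresholds below, which depend only on $D$ and $N$.

**Lemma 10.6.** *Almost surely, for almost every $x$, $\nu_x$ is the law of $-1/Z$, where*
$$Z=Z_0+D^{-1}\sum_ig_i.$$
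*Here $(g_i)$ is a Poisson process with intensity $D\bar\nu_x$ restricted to $\{|g|\le\Theta\}$. The variable $Z_0\in\mathbb S$ is independent of it, and for $j=0,1$,*
$$P(Z_0=E+ij)\ge\vartheta^je^{-\vartheta}\exp\big(-D(1-\bar\nu_x\{|g|\le\Theta\})\big).$$

*Proof.* Let $o$ be uniform in $B$, and let $\omega^o$ be $\omega$ with the edges at $o$ closed. The size of the tilt tends to $0$. So, up to $o(1)$ in total variation, the neighbors of $o$ given $\omega^o$ form a Poisson process of intensity $p(o-\cdot)$.

For a set $I$ of neighbors, let $G^I$ be the inverse, with probes, when $o$ is joined only to $I$. Apply Lemma 10.1(a),(b) to each neighbor $y\in B$ and each set $I$ of other neighbors. We have $p\le C/|B|$, the expected number of pairs $(y,I)$ is bounded, and $r_0\to\infty$. Hence
$$\mathsf d(G^I_{yy},G^\emptyset_{yy})\quad\text{and}\quad\chi_{oy}(G^I)1\{|G^I_{yy}|\le\Theta+1\}$$
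tend to $0$ in probability, simultaneously for all pairs. By (a) again, replacing $G^Y$ by $G^\emptyset$ does not change the limit of $\Xi_W$.

Call a neighbor $y$ *tame* if $y\in B$ and $|G^\emptyset_{yy}|\le\Theta$. Attach the other neighbors first, and let $Z_0$ be the resulting value of $-1/G_{oo}$. Then attach the tame ones one at a time. By Lemma 10.2, the final value is within $\mathsf d$-distance $o(1)$ of $Z_0+D^{-1}\sum_{y\text{ tame}}G^\emptyset_{yy}$.

Given $(o,\omega^o,Y)$, the two kinds of neighbors are independent Poisson processes. The intensity of the tame values converges to the stated one, which depends only on the limit measure and on $x=\lim o/W$. The other neighbors have mean number at most $D(1-\bar\nu_x\{|g|\le\Theta\})+o(1)$. If there are none, then $Z_0=E+i\eta+ij$, where $j$ is the independent Poisson number of probes at $o$.

Finally, given $\Xi_W$, the pair $(o/W,G^Y_{oo})$ has law $N^{-d}\Xi_W$. Passing to a joint limit proves the lemma. ∎

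We now study a fixed family $(\nu_x)$ with this property. Below, $o(1)$ refers to $D\to\infty$, and statements about $\nu_x$ hold for almost every $x$. Choose $\ell\ge1$ with $\int_{|y|>\ell}f\le D^{-2}$. Let $Q_j$ be the set of points at distance more than $j\ell$ from $Q^c$. Since $f(x)\asymp(1+|x|)^{-s}$, there is $C_f$ such that for every set $S$,
$$1-\bar\nu_y(S)\le C_f(1-\bar\nu_x(S))\qquad\text{if }|x-y|\le1.\tag{10.5}$$

We first move the measures off the real axis. Put $\mathsf A_h=\{g:\operatorname{Im}g\ge h,\ |g|\le1/h\}$.

**Lemma 10.7.** *There are $j\le C(D)\log N$ and $h\ge\exp(-C(D)N^{1/2})$ such that $\bar\nu_x(\mathsf A_h)\ge1-o(1)$ on $Q_j$.*

*Proof.* We have $Z=E+i$ with probability at least $\vartheta e^{-\vartheta-D}$. So $\bar\nu_x(\mathsf A_{1/5})\ge\vartheta e^{-D-2}$ on $Q_1$.

Given $h\le1/5$, put $h'=(h/4D)^3$ and
$$c_x=\bar\nu_x(\mathsf A_h),\qquad\pi_x=\nu_x\{|g|>2D/h\},\qquad\varpi_x=1-\bar\nu_x\{|g|\le2D/h\}.$$
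If some $g_i$ lies in $\mathsf A_h$, then $\operatorname{Im}Z\ge h/D$. If also $|Z|\le5D/h$, then $-1/Z\in\mathsf A_{h'}$. We claim that
$$\pi_x\le e^{-Dc_x},\qquad\nu_x(\mathsf A_{h'})\ge Dc_x\pi_x,\qquad\nu_x(\mathsf A_{h'})\ge(1-o(1))e^{-D\varpi_x}(1-e^{-Dc_x}).\tag{10.6}$$
The first bound holds because $|Z|<h/2D$ requires that no $g_i$ lie in $\mathsf A_h$. For the second, add exactly one point of $\mathsf A_h$ to such a sample. For the third, require that $Z_0=E$, that all $|g_i|\le2D/h$, that some $g_i\in\mathsf A_h$, and that there are at most $2D$ points.

Suppose $c_x\ge c$ on $Q_j$, and let $x\in Q_{j+1}$. The second bound gives $\bar\nu_x(\mathsf A_{h'})\ge c(D\varpi_x-1)$. This is at least $9^dc$ unless $D\varpi_x\le9^d+1$. In that case, (10.5) and the third bound give $\bar\nu_x(\mathsf A_{h'})\ge c_1\min(Dc,1)$, with $c_1>0$ independent of $D$. For large $D$ we conclude that
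$$\bar\nu_x(\mathsf A_{h'})\ge\min(9^dc,c_1)\quad\text{on }Q_{j+1}.$$

The mass thus reaches $c_1$ after $C(D)+\log N/\log9$ steps. At that point $\log(1/h)\le C(D)N^{1/2}$. The first bound in (10.6) now gives $D\varpi_x=o(1)$ one layer further in. The third bound and one more layer complete the proof. ∎

Next we contract toward $m$. Put
$$\Psi(g)=|g-m|^2/\operatorname{Im}g,\qquad\mathsf D_\varrho=\{\Psi\le\varrho\}.$$
If $g=-1/(E+\Sigma)$, then
$$g-m=mg(\Sigma-m),\qquad\Psi(g)=\Psi(\Sigma).\tag{10.7}$$

**Lemma 10.8.** *Given $\varrho_*>0$, there are $a_0>0$ and arbitrarily small $b>0$ such that the following holds for large $D$. If $\varrho\ge\varrho_*$ and $\bar\nu_x(\mathsf D_\varrho)\ge1-b$ on $Q_j$, then $\nu_x$ and $\bar\nu_x$ give mass at least $1-b$ to $\mathsf D_{(1-a_0)\varrho}$ on $Q_{j+3}$.*

*Proof.* Constants may depend on $\kappa$ and $\varrho_*$. On $\mathsf D_\varrho$ we have $\operatorname{Im}g\ge c/\varrho$ and $|g|\le C\varrho$. So for $x\in Q_j$, with probability $1-e^{-cD}$, we have $\operatorname{Im}Z\ge c/2\varrho$. In that case $-1/Z$ lies in the disc
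$$\mathsf H=\{|g|^2\le C\varrho\operatorname{Im}g\}.$$
Hence $D(1-\bar\nu_x(\mathsf H))=o(1)$ on $Q_{j+1}$.

Let $a_1\le1/10$ be small and $a_2=a_1^4$. For $a\in\{a_1,a_2\}$ and $w\in\mathbb C$, define
$$\mathsf C_a(w)=\{g\in\mathsf D_\varrho\setminus\mathsf D_{(1-a)\varrho}:|g-m-w|\le a|w|\}.$$
Call a sample at $x\in Q_{j+1}$ *regular* if the following hold:

- $Z_0=E$, and all $g_i$ lie in $\mathsf H$;
- the number of $g_i$ in $\mathsf D_\varrho$ is within $2bD$ of $D$, and there are at most $2bD$ others;
- each set $\mathsf C_a(w)$ contains at most $D(\bar\nu_x(\mathsf C_a(w))+b)$ points.

A sample is regular with probability $1-o(1)$. For the last condition, use the uniform law of large numbers for discs. For a regular sample put $\Sigma=Z-E$, $w=\Sigma-m$ and $g=-1/Z$. We claim that, if $b$ is small enough,
$$\Psi(g)>(1-a^4)\varrho\quad\Longrightarrow\quad\bar\nu_x(\mathsf C_a(w))\ge1-2a.\tag{10.8}$$

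By (10.7), the hypothesis says that $\varrho\operatorname{Im}\Sigma<|w|^2/(1-a^4)$. In particular $|w|\ge c$. Let $\Sigma'$ be the contribution to $\Sigma$ of the points outside $\mathsf D_\varrho$. Cauchy–Schwarz gives $|\Sigma'|^2\le Cb\varrho\operatorname{Im}\Sigma'\le Cb|w|^2$. So the mean $g_*$ of the points in $\mathsf D_\varrho$ satisfies
$$g_*-m=(1+O(\sqrt b))w,\qquad\operatorname{Im}g_*\le(1+O(b))\operatorname{Im}\Sigma.$$
Over these points, the average of
$$|g_i-g_*|^2+\big(\varrho\operatorname{Im}g_i-|g_i-m|^2\big)$$
equals $\varrho\operatorname{Im}g_*-|g_*-m|^2\le2a^4|w|^2$. Both summands are nonnegative. By Markov's inequality, their sum is at most $a^2|w|^2/4$ for all but a fraction $8a^2$ of the points. Those points lie in $\mathsf C_a(w)$, and there are at least $(1-a)D$ of them. This proves (10.8).

Put $a_0=a_2^4$. Suppose that some regular sample at $x\in Q_{j+2}$ has $\Psi(g)>(1-a_0)\varrho$. Then
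$$\bar\nu_x(\mathsf C_{a_2}(w_0))\ge1-2a_2\tag{10.9}$$
for some $w_0$. Let $|y-x|\le1$, and suppose that a regular sample at $y$ has $g\in\mathsf C_{a_2}(w_0)$. Then (10.8) applies to that sample with $a=a_1$. By (10.5), the sets $\mathsf C_{a_1}(w)$ and $\mathsf C_{a_2}(w_0)$ intersect. So $w_0/w=1+O(a_1)$, and hence $(g-m)/w=1+O(a_1)$.

By (10.7), this gives $g=\bar m+O(a_1)$. That is impossible for small $a_1$, since $\operatorname{Im}g\ge0$. Therefore $\nu_y(\mathsf C_{a_2}(w_0))=o(1)$ for $|y-x|\le1$. This contradicts (10.9) once $2a_2<\frac12\int_{|y|\le1}f$.

It follows that $\nu_x(\mathsf D_{(1-a_0)\varrho})\ge1-o(1)$ on $Q_{j+2}$, and the lemma follows. ∎

*Proof of Proposition 10.5.* We have $\mathsf A_h\subset\mathsf D_{4/h^3}$. Start from Lemma 10.7 and apply Lemma 10.8 at most $C(D)N^{1/2}$ times. This gives $\nu_x(\mathsf D_{\varrho_*})\ge1-b$ outside a boundary layer of width $C(D)N^{1/2}$. On $\mathsf D_{\varrho_*}$ we have $\mathsf d(g,m)\le\sqrt{\varrho_*}$. Hence
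$$\limsup_{W\to\infty}\delta_0\le\sqrt{\varrho_*}+b+C(D)N^{-1/2}.$$
Choose $\varrho_*$, $b$, $D$ and $N$ in that order. ∎
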